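\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools,fullpage,enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\hot}{\mathbin{\hat{\otimes}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
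\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{letthm}{Theorem}
\renewcommand{\theletthm}{\Alph{letthm}}

\begin{document}

\title[$p$-adic $L$-functions in deformation families of arbitrary rank]
{$p$-adic $L$-functions in universal deformation families of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $p$-adic $L$-function for the full $p$-adic family of automorphic Galois representations of a definite unitary group in $n$ variables, twisted by Hecke characters. No ordinarity or finite-slope condition is imposed, so the family has dimension $n(n+1)/2$, whereas the eigenvariety has dimension $n$. The function is defined on a finite cover of the spectrum of the big Hecke algebra. It interpolates critical values in all weights and for all local types at $p$, and it satisfies a functional equation. The key step is a finiteness theorem: the endomorphisms of completed cohomology which are scalar on every classical eigenspace form a finite module over the Hecke algebra.
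\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Loeffler \cite{Loe} has conjectured that a family of Galois representations carries a $p$-adic $L$-function as soon as it has one local subrepresentation at $p$ of the right rank. This condition is much weaker than ordinarity, so the conjecture predicts $p$-adic $L$-functions on spaces much larger than eigenvarieties. In \cite{Loe}, and in the work of Hao and Loeffler \cite{HL}, it is confirmed for the Rankin--Selberg product of a Hida family with a universal deformation family of rank two.

That construction depends on a special property of $\GL_2$: the big Hecke algebra is dual to the space of $q$-expansions. The universal deformation is therefore itself a $p$-adic modular form, and can be inserted into a zeta integral. Nothing of the kind is available in higher rank. For unitary groups, Eischen, Harris, Li and Skinner \cite{EHLS} construct $p$-adic $L$-functions over Hida families; they note that completed cohomology should give more general families, but do not treat them. Marcil \cite{Mar} allows supercuspidal components at $p$, in $P$-ordinary families along which the type varies only by twisting. For a group of rank $n$, these families have at most $n$ parameters.

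In this paper we treat families of rank $n$ with no condition at $p$. They have $n(n+1)/2$ parameters. We tensor them with the family of Hecke characters of an imaginary quadratic field; for $n=2$ this corresponds to the case of \cite{HL} in which the Hida family has complex multiplication. We first construct the $p$-adic $L$-function as an \emph{operator} on completed cohomology, and then prove that every operator of this kind is integral over the Hecke algebra.

\subsection{Outline of the construction}

Let $F$ be an imaginary quadratic field in which the odd prime $p=\fp\bar\fp$ splits, and let $G$ be a definite unitary group for $F/\QQ$ in $n\geq 2$ variables. Put
\[ d=n(n-1)/2,\qquad D=n(n+1)/2 .\]
Let $\TT$ be the big Hecke algebra of $G$, of any tame level, localised at an absolutely irreducible residual representation $\bar\rho$. We make no assumption on $\bar\rho$ at $p$. Then $\Spec\TT$ is the Zariski closure of the automorphic points in the universal deformation space of $\bar\rho$. A classical point $x$ has a Galois representation $\rho_x$ and a weight $\lambda=(\lambda_1\geq\dots\geq\lambda_n\geq0)$, and its level at $p$ is arbitrary. Let $\Gamma$ be the ray class group of $F$ of conductor $Np^\infty$. A Hecke character $\psi$ of conductor dividing $Np^\infty$ has \emph{weight $k$} if $\psi_\infty(z)=z^k$.

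\begin{letthm}[Theorem \ref{thm:main}]\label{thmA}
There is a reduced ring $\cZ\supseteq\TT$, finite as a $\TT$-module, to which each classical point extends canonically, and a unique $\cL\in\cZ\hot\cO_{\CC_p}[[\Gamma]]$ with the following property. For every classical point $x$, of weight $\lambda$, and every $\psi$ of weight $k\geq n$,
\[
 \cL(x,\psi)=A(\lambda,k)\,\frac{L^S(\rho_x\otimes\psi,0)}{\gamma_\fp(\rho_x\otimes\psi,0)},\qquad
 A(\lambda,k)=c\,(-2\pi i)^{d+|\lambda|}\Big(\frac{\Omega_p}{\Omega_\infty}\Big)^{nk+2|\lambda|}\prod_{j=1}^n(k+\lambda_j-j)!\,,
\]
where
\begin{itemize}
 \item $L^S$ is the $L$-function without its Euler factors at $p$ and at the bad primes,
 \item $\gamma_\fp$ is the local $\gamma$-factor at $\fp$,
 \item $\Omega_\infty$ and $\Omega_p$ are CM periods of $F$,
 \item $c\in\overline{\QQ}^\times$ is independent of $x$ and $\psi$.
\end{itemize}
\end{letthm}

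Central values are included: they are the case $k=n$. The ring $\cZ$ has an intrinsic definition, and its finiteness is our second result.

\begin{letthm}[Theorem \ref{thm:finite}]\label{thmB}
Let $\cZ$ be the ring of endomorphisms of the $\bar\rho$-part of completed cohomology which act by a scalar on the classical forms with each given system of Hecke eigenvalues. Then $\cZ$ is finite over $\TT$. Both rings are finite and torsion-free over a power series ring in $D$ variables over $\ZZ_p$.
\end{letthm}

This can be viewed as a global $p$-adic counterpart of the theorem of Dat, Helm, Kurinczuk and Moss \cite{DHKM} that the Bernstein centre is finite over the excursion algebra when $\ell\neq p$.

The proof of Theorem \ref{thmB} compares two estimates. Counting classical eigensystems of bounded weight shows that $\cZ/p$ grows no faster than a ring of dimension $D$. On the other hand, $\cZ/p$ lies in a module whose associated graded is free over a polynomial ring on $D$ elements of $\TT$. Together these force finite generation. To find the $D$ elements we need to bound the Gelfand--Kirillov dimension of a mod $p$ Hecke eigenspace. The link between such bounds and flatness is due to Gee and Newton \cite{GN}, and a bound for $\GL_2$ is proved in \cite{BHHMS}. We use the method of Sorgdrager \cite{Sor}, who computed symbols of Casimir operators for an Iwahori $p$-valuation in order to treat Banach representations of $\GL_2$. We apply it to $\GL_n$ and in families, using the infinitesimal characters of Dospinescu, Pa\v{s}k\=unas and Schraen \cite{DPS}.

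The operator in Theorem \ref{thmA} comes from the doubling method \cite{GPSR}. Our Eisenstein series are variants of those of \cite{Eis,EHLS}, and the use of the Godement--Jacquet functional equation at $p$ also follows \cite{EHLS}. We restrict these series to a modular curve through the relevant CM point. This allows us to reach all weights $\lambda$ using only Katz's results on elliptic modular forms.

\subsubsection*{Compatibility with conjectures}
At $p$, the representation $\operatorname{Ind}_F^\QQ(\rho_x\otimes\psi)$ is the sum of a $\fp$-part and a $\bar\fp$-part. In the range of Theorem \ref{thmA}, the first has Hodge--Tate weights $k+\lambda_j+1-j\geq1$ and the second has weights $\leq0$. So the $\fp$-part is a Panchishkin subfamily in the sense of \cite{Loe}, and the factorials and the $\gamma$-factor in our formula are the ones attached to it.

Our result falls short of the conjecture in two respects. First, the conjecture predicts a function on $\Spec\TT$ itself, and we do \emph{not} prove that the finite map $\Spec\cZ\to\Spec\TT$ has degree one. Corollary \ref{cor:congruences} records what we obtain on $\Spec\TT$. Second, we state the interpolation formula only for critical values at or to the right of the centre.

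\subsubsection*{Functional equation}
Let $\cL^\dagger$ be the image of $\cL$ under the involution $\psi\mapsto\psi^\dagger=(\psi^c)^{-1}|\cdot|_F^n$, where the superscript $c$ denotes complex conjugation. Following \cite{HL}, we use the universal $\gamma$-factors $\boldsymbol\gamma_v$ of Helm and Moss \cite{HM} at the bad places.

\begin{letthm}[Theorem \ref{thm:FE}]
There is a fourth root of unity $w$ such that
\[ \cL=w\cdot[-1_{\bar\fp}]^n\cdot\prod_{v\mid S,\ v\nmid p}\boldsymbol\gamma_v\cdot\cL^\dagger ,\]
where $[-1_{\bar\fp}]\in\Gamma$ is the class of $-1\in F_{\bar\fp}^\times$.
\end{letthm}

\subsection{Notations and conventions}

Fix $F\subset\CC$ and an isomorphism $\CC\cong\CC_p$, and let $\fp$ be the prime that they determine. Let $V$ be a positive definite hermitian space of dimension $n$ over $F$, and $G=\mathrm U(V)$. A basis of $V$ gives $G(\mathbb R)\subset\GL_n(\CC)$ and $G(\QQ_p)=\GL_n(F_\fp)=\GL_n(\QQ_p)$. We write $(r_\lambda,W_\lambda)$ for the polynomial representation of $\GL_n$ of highest weight $\lambda$, and $|\lambda|=\sum\lambda_j$.

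Let $S$ be a finite set of primes containing $2$, $p$ and the primes at which $F$ or $V$ ramifies. Let $K^p=\prod K_\ell$ be a tame level, with $K_\ell$ the stabiliser of a self-dual lattice for $\ell\notin S$. The integer $N$ is a product of primes of $S\setminus\{p\}$. A character $\psi$ of weight $k$ has the $p$-adic avatar $\hat\psi(a)=\psi(a)a_\infty^{-k}a_\fp^k$, which is a character of $\Gamma$. Let $\mathbf e$ be the character of $\bA/\QQ$ with $\mathbf e_\infty(x)=e^{2\pi ix}$. All $\gamma$-factors are taken with respect to $\mathbf e^{-1}\circ\operatorname{Tr}_{F/\QQ}$. The cyclotomic character has Hodge--Tate weight $1$.

\section{Deformation rings and Hecke algebras}

\subsection{Completed cohomology}

Let $X=G(\QQ)\backslash G(\bA_f)/K^p$. Let $\mathfrak I\subset M_n(\ZZ_p)$ be the order of matrices which are upper triangular modulo $p$, and let $K=1+p\mathfrak I$. The group $K$ is torsion-free, and $G(\QQ)$ is dense in $G(\QQ_p)$. Hence $X$ is a finite disjoint union of free orbits $g_jK$ with $g_j\in G(\bA_f^p)$, and $G(\bA^p_f)$ has dense image in $X$.

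A \emph{form of weight $\lambda$} is a locally constant function $\phi:G(\bA_f)/K^p\to W_\lambda^\vee$ satisfying $\phi(\alpha g)=\phi(g)r_\lambda(\alpha)^{-1}$ for $\alpha\in G(\QQ)$. These forms realise the automorphic representations $\sigma$ of $G$ with $\sigma_\infty\cong W_\lambda$. The coordinates of
\[\hat\phi(g)=\phi(g)r_\lambda(g_p)\]
are continuous functions on $X$.

Let $\cO=W(\FF)$ for a sufficiently large finite field $\FF$. The Hecke operators at split primes outside $S$ act on the continuous functions $C(X,\cO)$, and the closed algebra that they generate is semilocal. Let $(\TT,\fm)$ be a local factor with residue field $\FF$ whose residual representation $\bar\rho$ is absolutely irreducible. Put
\[ \cC=C(X,\cO)_\fm,\qquad M=\operatorname{Hom}_\cO(\cC,\cO),\qquad \Lambda=\cO[[K]] .\]
Then $M$ is free over $\Lambda$, with a basis $e_1,\dots,e_h$ which we fix. A bar will denote reduction modulo $p$.

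For an open normal subgroup $U\subseteq K$, let $\cA(m,U)$ be the space of $f\in\cC[1/p]$ such that $u\mapsto f(gu)$ is a polynomial of degree $\leq m$ on $U$ for every $g$. Over $\CC_p$, it is the $\fm$-part of the span of the coordinates of the $\hat\phi$, where $\phi$ is fixed by $U$ and $|\lambda|\leq m$; see \cite[\S3.2]{Em}. The ring $\TT$ acts semisimply on $\cA(m,U)$. The eigensystems which occur are the \emph{classical points}.

We use the following known facts \cite{Lab,Shin,CH,Car}.
\begin{itemize}
 \item $\TT$ is a quotient of the universal deformation ring of $\bar\rho$. In particular it is Noetherian, and carries a representation $\rho:G_{F,S}\to\GL_n(\TT)$.
 \item If $\sigma$ gives the classical point $x$, it has a base change $\Pi$ to $\GL_n/F$, compatible with $\sigma$ at $p$ and outside $S$. This $\Pi$ is cuspidal, tempered and conjugate self-dual, and $\rho_x$ corresponds to $\Pi\otimes|\det|^{(1-n)/2}$ at every finite place. In particular $x$ determines $\Pi$.
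 \item The Hodge--Tate weights of $\rho_x$ at $\fp$ are the $\lambda_j+1-j$.
\end{itemize}
We write $L(\rho_x\otimes\psi,s)=L(s+\frac{1-n}2,\Pi\otimes\psi)$, and similarly for $\gamma$-factors.

\begin{defi}
Let $\cZ$ be the ring of $\cO$-linear endomorphisms of $\cC$ whose restriction to each $\cA(m,U)$ agrees with that of some element of $\TT[1/p]$.
\end{defi}

Each classical point $x$ extends to $\cZ$, by taking the eigenvalue on the $x$-eigenspace. The spaces $\cA(0,U)$ have dense union, so $\cZ$ embeds in $\prod_x\CC_p$ and is commutative and reduced. It is a closed subring of $\End_\Lambda(M)$. If $z$ is an endomorphism of $\cC$ and $pz\in\cZ$, then $z\in\cZ$; hence $\bar\cZ$ acts faithfully on $\bar M$.

\begin{thm}\label{thm:finite}
There are $t_1,\dots,t_D\in\fm$ such that $\cZ$ is a finitely generated torsion-free module over the power series ring $\cO[[t_1,\dots,t_D]]$.
\end{thm}

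The rest of this section is devoted to the proof.

\subsection{Filtrations}

For a matrix $Y$ put $\val(Y)=\min_{i,j}\big(v_p(Y_{ij})+\frac{j-i}n\big)$. Let $c_0=\frac1{p-1}+\frac1{2n}$, so that $c_0<1$. Then $\omega(g)=\val(g-1)-1+c_0$ is a $p$-valuation on $K$, and
\begin{equation}\label{eq:comm}
\omega([g,g'])\geq\omega(g)+\omega(g')+1-c_0 .
\end{equation}
It has an ordered basis consisting of $g_{ij}=\exp(pE_{ij})$ for $i\leq j$ and $g_{ij}=\exp(p^2E_{ij})$ for $i>j$. The numbers $\omega_{ij}=\omega(g_{ij})$ lie strictly between $\frac1{p-1}$ and $\frac p{p-1}$.

Elements of $\Lambda$ are ordered power series in the $b_{ij}=g_{ij}-1$. For rational $0<s\leq1$, let $v_s$ be the Gauss valuation with $v_s(p)=1$ and $v_s(b_{ij})=s\omega_{ij}$. It defines a ring filtration, and $v_s(g-1)\geq s\omega(g)$ for all $g\in K$ \cite[\S4]{ST}. By \eqref{eq:comm}, the symbols $y_{ij}$ of the $b_{ij}$ commute. Thus $\gr\Lambda$ is the polynomial ring $\FF[\varepsilon,y]$, where $\varepsilon$ is the symbol of $p$, and $\gr\bar\Lambda=\FF[y]$. Let $\mathcal D_s$ be the completion of $\Lambda[1/p]$ for $v_s$.

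The \emph{dimension} of a finitely generated $\bar\Lambda$-module is the Krull dimension of its associated graded module. The ring $\bar\Lambda$ is Auslander regular, and dimension and grade add up to $n^2$. Consequently \cite{Bj}:
\begin{equation}\label{eq:auslander}
\text{a module of projective dimension $\leq i$ has no non-zero submodule of dimension $<n^2-i$.}
\end{equation}

Let $t=(t_1,\dots,t_e)$ be a sequence in $\fm$. It makes $M$ a quotient of $\Lambda[[t]]^h$. The $t$-adic graded module $\gr_t\bar M$ is a quotient of $\bar\Lambda[t]^h$, and inherits a filtration from that of $\bar\Lambda$. Let $\cG(t)$ be the resulting bigraded $\FF[t,y]$-module. For rational $a>0$, extend $v_s$ to $\Lambda[[t]]$ by giving each $t_i$ the valuation $a$. Let $\mathcal D_{a,s}$ be the corresponding completion of $\Lambda[[t]][1/p]$.

\begin{lemma}\label{lem:stable}
Suppose that $a$ and $s/a$ are sufficiently small. Then, for the quotient filtrations,
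\[ \gr\bar M=\cG(t),\qquad \gr\big(\mathcal D_{a,s}\otimes_{\Lambda[[t]]}M\big)=\cG(t)[\varepsilon^{\pm1}] .\]
\end{lemma}

\begin{proof}
Choose a bigraded exact sequence $L_2\to L_1\to L_0\to\cG(t)\to0$, with the $L_i$ finite free over $\FF[t,y]$ and $L_0$ free on $e_1,\dots,e_h$. We lift it in three steps: to $\bar\Lambda[t]$ with cokernel $\gr_t\bar M$, then to $\bar\Lambda[[t]]$ with cokernel $\bar M$, and then to $\Lambda[[t]]$ with cokernel $M$. The first two steps are the usual lifting of a graded free resolution over a complete filtered ring. The third is possible because $M$ has no $p$-torsion.

Consider the matrix entry from a basis vector of bidegree $(j,l)$ to one of bidegree $(j',l')$. Each of its terms is of one of three kinds:
\begin{enumerate}[(i)]
\item it is divisible by $p$;
\item it has $t$-degree greater than $j-j'$;
\item it has $t$-degree $j-j'$ and $\omega$-degree at least $l-l'$.
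\end{enumerate}
The terms of kind (iii) with $\omega$-degree exactly $l-l'$ reduce to the original entry.

Give a basis vector of bidegree $(j,l)$ the valuation $aj+sl$. Choose $a$ and $s$ so that $aj+sl<1$ and $sl<a$ for the finitely many bidegrees which occur. Then the terms of kinds (i) and (ii) have valuation greater than $a(j-j')+s(l-l')$. So the lifted complex is filtered. Its associated graded is the original complex over $\bar\Lambda[[t]]$, and is the original complex tensored with $\FF[\varepsilon^{\pm1}]$ over $\mathcal D_{a,s}$.

These graded complexes are exact at $L_1$, and the filtrations are discrete. Therefore the lift of $L_1\to L_0$ is strict, and the formation of its cokernel commutes with $\gr$.
\end{proof}

\subsection{Casimir operators}

Let $P_k$ be the sum of the principal $k\times k$ minors of a matrix. Let $C_k$ be an element of the centre of $U(\mathfrak{gl}_n)$ with leading term $P_k((E_{ij}))$. We regard it as a central element of $\mathcal D_s$, by means of the series $\log g_{ij}$. In this subsection, $t$ is a sequence generating $\fm$.

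\begin{lemma}[cf.\ {\cite[Theorem 1.1]{DPS}}]\label{lem:sen}
There is a power series $\zeta_k(t)$ over $\cO[1/p]$, convergent on the open unit polydisc, such that $C_k=\zeta_k(t)$ on $\mathcal D_s\otimes_\Lambda M$ for all sufficiently small $s$.
\end{lemma}

\begin{proof}
The scalar by which $C_k$ acts on $W_\lambda^\vee$ is a symmetric polynomial in the $\lambda_j+1-j$. The Sen polynomial of $\rho$ at $\fp$ has coefficients which are analytic on the generic fibre of $\operatorname{Spf}\TT$ \cite{Sen}. This fibre is a closed subspace of the open polydisc, so analytic functions on it extend to the polydisc. We thus obtain a series $\zeta_k$ which agrees with $C_k$ on the dual of every $\cA(m,K)$.

Some power of $\fm$ maps $M$ into its product with the maximal ideal of $\Lambda$. Hence $\zeta_k(t)$ converges to an operator on the Banach module $\mathcal D_s\otimes M$. Suppose that $s\omega_{ij}<\frac1{p-1}$ for all $i,j$. By Amice's theorem on Mahler expansions, $\mathcal D_s$ then embeds in the dual of the space of rigid analytic functions on $K$. Polynomials are dense in that space. So an element of $\mathcal D_s\otimes M$ which vanishes on every $\cA(m,K)$ is zero, and the Lemma follows.
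\end{proof}

Write a matrix as $y=y^++y^-$, with $y^+$ upper triangular and $y^-$ strictly lower triangular. Let
\[ \mathcal N=\{y\in M_n(\overline\FF_p): y^++\varepsilon y^-\text{ is nilpotent for every }\varepsilon\in\overline\FF_p\}. \]

\begin{prop}\label{prop:support}
The support of $\gr(M/\fm M)$ is contained in $\mathcal N$.
\end{prop}

\begin{proof}
Fix a small $a$, and let $s=p^{-m}$ with $m$ large. The function $l\mapsto p^ls\omega_{ij}-l$ on integers has a strict minimum at $l=m$, because $\frac1{p-1}<\omega_{ij}<\frac p{p-1}$. So $b_{ij}^{p^m}/p^m$ is the unique dominant term of $\log(1+b_{ij})$. It follows that $p^{m+1}E_{ij}$ has valuation $c_0+\frac{j-i}n$. Its symbol is $y_{ij}^{p^m}$ if $i\leq j$, and $\varepsilon^{-1}y_{ij}^{p^m}$ if $i>j$.

In each monomial of $P_k$, the differences $j-i$ add up to zero. The terms of $p^{(m+1)k}C_k$ of order less than $k$ have valuation at least $m-O(1)$. So for large $m$, the element $p^{(m+1)k}C_k$ has valuation $kc_0$ and symbol
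\begin{equation}\label{eq:symbol}
 P_k(Y^++\varepsilon^{-1}Y^-),\qquad Y=(y_{ij}^{p^m}) .
\end{equation}

By Lemma \ref{lem:sen} and continuity, we have $C_ke_i=\zeta_k(t)e_i$ in $\mathcal D_{a,s}\otimes_{\Lambda[[t]]}M$. The valuation of $\zeta_k(t)$ in $\mathcal D_{a,s}$ depends on $a$ but not on $m$. Hence $p^{(m+1)k}\zeta_k(t)$ has valuation greater than $kc_0$ for large $m$. By Lemma \ref{lem:stable}, the element \eqref{eq:symbol} therefore annihilates $\cG(t)[\varepsilon^{\pm1}]$.

Each coefficient of \eqref{eq:symbol}, as a polynomial in $\varepsilon^{-1}$, thus annihilates $\cG(t)$. In particular it annihilates the part of $t$-degree zero, which is $\gr(M/\fm M)$. These coefficients, for $1\leq k\leq n$, are the $p^m$-th powers of equations defining $\mathcal N$.
\end{proof}

The next argument is modelled on Laumon's theorem that the global nilpotent cone is Lagrangian \cite{Lau}.

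\begin{lemma}\label{lem:cone}
We have $\dim\mathcal N\leq d$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the function field of an irreducible component of $\mathcal N$, and $y\in M_n(\kappa)$ its generic point. The dimension of the component is $\dim_\kappa\Omega$, where $\Omega=\Omega_{\kappa/\overline\FF_p}$, and $\Omega$ is spanned by the $\mathrm dy_{ij}$.

The matrix $Y=y^++\varepsilon y^-$ over $\kappa(\varepsilon)$ is nilpotent. Choose a complete flag for which it is strictly triangular. The flag variety is proper, so this flag extends over $\mathbb P^1_\kappa$. Near any point it is given by the columns of a regular invertible matrix $g$, and $\nu=g^{-1}Yg$ is strictly upper triangular. With the convention $\mathrm d\varepsilon=0$, put
\[ \vartheta=\tr(Y\,\mathrm dg\,g^{-1})=\tr(\nu\, g^{-1}\mathrm dg)\in\Omega\otimes_\kappa\kappa(\varepsilon).\]
This is unchanged when $g$ is multiplied on the right by an invertible upper triangular matrix. So $\vartheta$ is regular on $\bA^1_\kappa$ and $\vartheta/\varepsilon$ is regular at $\infty$. Thus $\vartheta=\vartheta_0+\varepsilon\vartheta_1$ with $\vartheta_0,\vartheta_1\in\Omega$.

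By the Bruhat decomposition we may take $g(0)=uw$, with $u$ upper unipotent and $w$ a permutation matrix. Then $\vartheta_0=\tr(y^+\mathrm du\,u^{-1})=0$. In the same way we may take $g(\infty)=uw$ with $u$ lower unipotent, and then $\vartheta_1=\tr(y^-\mathrm du\,u^{-1})=0$. Hence $\vartheta=0$.

At $\varepsilon=1$ we may take $g=wu$ with $u$ lower unipotent, since the translates of the big cell cover the flag variety. Put $q=\nu u^{-1}$. Then
\[ 0=\vartheta(1)=\sum_{i>j}q_{ji}\,\mathrm du_{ij},\qquad\text{and so}\qquad \sum_{i>j}\mathrm dq_{ji}\wedge\mathrm du_{ij}=0 .\]
The matrix $\nu$ is the strictly upper triangular part of $qu$, so it is a polynomial in the $2d$ elements $q_{ji},u_{ij}$ with $i>j$. The same is true of $y=g\nu g^{-1}$. The differentials of these $2d$ elements therefore span $\Omega$. They embed $\Omega^\vee$ in $\kappa^{2d}$ as an isotropic subspace for the standard symplectic form, and so $\dim_\kappa\Omega\leq d$.
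\end{proof}

\begin{cor}\label{cor:regular}
The ideal $\fm$ contains an $\bar M$-regular sequence of length $D$.
\end{cor}

\begin{proof}
Suppose that $t_1,\dots,t_i$ is a regular sequence with $i<D$, and let $Q=\bar M/(t_1,\dots,t_i)\bar M$. This has projective dimension at most $i$ over $\bar\Lambda$. By the Artin--Rees lemma, $Q[\fm]$ embeds in $Q/\fm^jQ$ for large $j$. By Proposition \ref{prop:support} and Lemma \ref{lem:cone}, it therefore has dimension at most $d=n^2-D$. So $Q[\fm]=0$ by \eqref{eq:auslander}.

The $\TT$-module $Q$ has finitely many associated primes. Indeed, if $\mathfrak q$ is maximal among the annihilators of non-zero elements, then $Q[\mathfrak q]$ is a non-zero $\bar\Lambda$-submodule whose only associated prime is $\mathfrak q$, and we conclude by Noetherian induction. None of these primes is $\fm$, so prime avoidance gives $t_{i+1}$.
\end{proof}

\subsection{Finiteness over the Hecke algebra}

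Let $\mathfrak n$ be the maximal ideal of $\bar\Lambda$.

\begin{lemma}\label{lem:count}
The image of $\cZ$ in $\End(\bar M/\mathfrak n^j\bar M)$ has dimension $O(j^D)$ over $\FF$.
\end{lemma}

\begin{proof}
Choose $r$ with $j\leq p^r<pj$, and put $m=n^2p^r$. We have $g^{p^r}-1\in\mathfrak n^j$ for $g\in K$. So the dual of $\bar M/\mathfrak n^j\bar M$ consists of functions in $\bar\cC\cong C(K,\FF)^h$ which are invariant under $K^{p^r}=1+p^{r+1}\mathfrak I$. Such a function depends only on the $n^2$ coordinates of $(g-1)/p\in\mathfrak I$ modulo $p^r$. By its Mahler expansion, it is the reduction of an element of $\cA(m,K)\cap\cC$.

The ring in question is therefore a quotient of the image of $\cZ$ in $\End(\cA(m,K))$. That image is $\cO$-free, and by the definition of $\cZ$ its rank is the number of eigensystems in $\cA(m,K)$. The space of forms of weight $\lambda$ and level $K$, localised at $\fm$, has dimension $h\dim W_\lambda$. So the number of eigensystems is at most
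\[ h\sum_{|\lambda|\leq m}\dim W_\lambda=O(m^{n+d})=O(j^D).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $t=(t_1,\dots,t_D)$ be as in Corollary \ref{cor:regular}, and put $Q=\bar M/t\bar M$. Then $\gr_t\bar M=Q[t]$. Fix $a$ and $s$ as in Lemma \ref{lem:stable}. We obtain a separated filtration on $\bar M$ with
\[\gr\bar M=(\gr Q)\otimes_\FF\FF[t].\]
This is free over $\FF[t]$. In particular $\bar M$ is torsion-free over $\FF[[t]]$, and so $M$ and $\cZ$ are torsion-free over $\cO[[t]]$.

The map $z\mapsto(ze_1,\dots,ze_h)$ embeds $\bar\cZ$ in $\bar M^h$ as an $\FF[[t]]$-submodule. Give $\bar\cZ$ the induced filtration. Then $\gr\bar\cZ$ is a graded submodule of the free $\FF[t]$-module $(\gr Q)^h\otimes\FF[t]$.

We have $\operatorname{Fil}^l\bar M\supseteq\mathfrak n^j\bar M$ for some $j=O(l)$. So Lemma \ref{lem:count} gives a constant $C$ such that
\[ \dim_\FF\big(\bar\cZ/\operatorname{Fil}^l\bar\cZ\big)\leq C\,l^D\qquad(l\geq1).\]
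If $\gr\bar\cZ$ contains $r$ homogeneous elements which are independent over $\FF[t]$, the left side is at least $r(l/a)^D/D!+O(l^{D-1})$. Hence $r\leq Ca^DD!$, and $\gr\bar\cZ$ has finite rank.

A submodule of finite rank of a free module lies in a finite free direct summand. So $\gr\bar\cZ$ is finitely generated over $\FF[t]$, and hence $\bar\cZ$ is finitely generated over $\FF[[t]]$. As $\cZ$ is compact, Nakayama's lemma completes the proof.
\end{proof}

\section{The \texorpdfstring{$p$}{p}-adic \texorpdfstring{$L$}{L}-function}

\subsection{The Eisenstein series}

Write $\cO_F=\ZZ+\ZZ\tau_0$ with $\operatorname{Im}\tau_0>0$, and put $\delta=\tau_0-\bar\tau_0$, which is a $p$-adic unit. Let $a\mapsto a^*$ be the adjoint on $\End_F(V)$, and $\fh$ the space of self-adjoint elements. Let $H$ be the group of $h=\begin{psmallmatrix}a_h&b_h\\c_h&d_h\end{psmallmatrix}\in M_2(\End V)$ with $h^*Jh=J$, where $J=\begin{psmallmatrix}0&-1\\1&0\end{psmallmatrix}$. It contains $\SL_2$. It also contains the Siegel parabolic $P$, whose elements are the products $\mathbf m(a)\mathbf n(b)$, where $\mathbf m(a)=\diag(a,(a^*)^{-1})$ and $\mathbf n(b)=\begin{psmallmatrix}1&b\\0&1\end{psmallmatrix}$ with $b\in\fh$. The doubling embedding $G\times G\to H$ is
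\[ \iota(g,g')=\begin{pmatrix}\tau_0&\bar\tau_0\\1&1\end{pmatrix}\begin{pmatrix}g&0\\0&g'\end{pmatrix}\begin{pmatrix}\tau_0&\bar\tau_0\\1&1\end{pmatrix}^{-1}.\]
We have $\iota(g,g)=\mathbf m(g)$. Since $V$ is anisotropic, $\iota(G(\QQ),1)$ is a set of representatives for $P(\QQ)\backslash H(\QQ)$. We use $\fp$ to identify $H(\QQ_p)$ with $\GL_{2n}(\QQ_p)$, and $\fh\otimes\QQ_p$ with $M_n(\QQ_p)$.

Let $\psi$ have weight $k\geq n$. From now on $s$ is a complex variable. A \emph{section} is a smooth function satisfying $f(\mathbf m(a)\mathbf n(b)h)=\psi(\det a)|\det a|_F^sf(h)$. We choose the following local sections.
\begin{itemize}
\item For $\ell\notin S$, $f_\ell$ is the normalised spherical section.
\item For $\ell\in S\setminus\{p\}$, $f_\ell$ is supported on the open set $P(\QQ_\ell)\iota(K_\ell,1)$, and equals $1$ on $\iota(K_\ell,1)$.
\item At $p$, let $\xi$ be a locally constant function on $K$, extended by zero to $M_n(\QQ_p)$. The section $f_\xi$ is supported on $PJP$, and $f_\xi(J\mathbf n(b))=\Phi_\xi(b)$, where $\Phi_\xi$ is the Schwartz function with
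\begin{equation}\label{eq:Phi}
\int\Phi_\xi(b)\,\mathbf e_p(-\tr\beta b)\,db=\psi_\fp(\det u_\beta)\,\xi(u_\beta),\qquad u_\beta:=-\beta/\delta .
\end{equation}
\end{itemize}
For $g,g'\in G(\bA_f^p)$, put
\[ f_{\xi,g,g'}(h)=\psi(\det g')^{-1}f_\xi(h_p)\prod_{\ell\neq p}f_\ell\big(h_\ell\,\iota(g_\ell,g'_\ell)\big).\]
Let $\eta$ be the quadratic character of $F/\QQ$, and let $\Delta(s)=\prod_{j=0}^{n-1}L^S(2s-j,\psi|_{\bA^\times}\eta^j)$. For a section $f$ on $H(\bA_f)$ and $\tau$ in the upper half-plane, define
\[
E(\tau,s;f)=\Delta(s)\sum_{h\in P(\QQ)\backslash H(\QQ)}f(h)\,\frac{\det(h)^k}{\det(c_h\tau+d_h)^{k}}\left(\frac{(\operatorname{Im}\tau/\operatorname{Im}\tau_0)^n}{|\det(c_h\tau+d_h)|^2}\right)^{s}.
\]
This is the restriction to scalar matrices of a Hermitian Eisenstein series. It converges for $\operatorname{Re}s$ large and continues meromorphically.

\begin{prop}\label{prop:qexp}
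The series $E(\tau,s;f_{\xi,g,g'})$ is regular at $s=0$. Its value there is a modular form of weight $nk$ and level $\Gamma(N')\cap\Gamma_1(p^r)$, for some $r$ and some $N'$ prime to $p$ and independent of $\xi$. This value is $B_k\mathcal E_\xi$, where
\[
\mathcal E_\xi=\sum_{\beta\in\fh,\ \beta>0}a_\psi(\beta)\,\hat\psi_\fp(\det u_\beta)\,\xi(u_\beta)\,q^{\tr\beta},\qquad
B_k=\frac{(2\pi i\delta)^{nk}}{c\,(-2\pi i)^d\prod_{j=1}^n(k-j)!},
\]
and $c\in\overline\QQ^\times$ is a constant. The numbers $a_\psi(\beta)$ do not depend on $\xi$. Given $\beta$ with $u_\beta\in K$ and a finite set of characters $\psi$, there is an element of $\cO_{\CC_p}[\Gamma]$ whose value at each $\hat\psi$ is $a_\psi(\beta)$.
\end{prop}

\begin{proof}
Because of the support of $f_\xi$, only the cosets of the $J\mathbf n(b)$ contribute. So the coefficient indexed by $\beta\in\fh$ is a product of local integrals of $f_v(J\mathbf n(b))\,\mathbf e_v(-\tr\beta b)$ over $b$. The integral at $p$ is \eqref{eq:Phi}, so only invertible $\beta$ occur. For these we use the following standard results. We normalise the measures at finite places so that a lattice has volume $1$.
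\begin{itemize}
\item For $\ell\notin S$, the spherical integral times the Euler factor of $\Delta(s)$ is a polynomial in $\psi_\ell(\ell)\ell^{-2s}$. Its coefficients are integers independent of $\psi$, and it equals $1$ for almost all $\ell$ \cite[Theorem 13.6]{Shi}. By the Iwasawa decomposition, translating the section only changes $\beta$ and multiplies the result by a root of unity, an integral power of $\ell$ and a value of $\psi_\ell|\cdot|^s$.
\item For $\ell\in S\setminus\{p\}$, the integral equals the integral over any sufficiently large lattice \cite{Kar}. It is therefore a finite combination of values of $\psi_\ell|\cdot|^s$, with coefficients in $\ZZ[1/\ell,\mu_{\ell^\infty}]$. The same combination works for all $\psi$ in a finite set.
\item The archimedean integral is regular at $s=0$, and vanishes there unless $\beta>0$. For $\beta>0$ it equals $(-2\pi i)^{nk-d}\det(\beta)^{k-n}q^{\tr\beta}/\prod_j(k-j)!$, up to a non-zero algebraic constant independent of $k$ and $\beta$. The Fourier series converges locally uniformly near $s=0$ \cite[\S\S18--19]{Shi}.
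\end{itemize}
We have $\det(\beta)^k\psi_\fp(\det u_\beta)=(-\delta)^{nk}\hat\psi_\fp(\det u_\beta)$. So the stated expansion holds, with $a_\psi(\beta)$ the product of the unit $\det(\beta)^{-n}$ and the factors at the primes $\ell\neq p$.

The same calculation shows that the Hermitian series is holomorphic on its symmetric domain at $s=0$, so its restriction is a modular form by Koecher's principle. Finally, $\Phi_\xi$ is invariant under translation by $M_n(\ZZ_p)$. So the stabiliser of $f_\xi$ in $\SL_2(\ZZ_p)$ is an open subgroup containing $\mathbf n(\ZZ_p)$, which gives the level.
\end{proof}

\subsection{Evaluation at a CM point}

Let $\mathcal E_0$ be an elliptic curve over $\overline\QQ$ with CM by $\cO_F$. Choose a differential which generates its N\'eron differentials at our place above $p$, and which has period lattice $\Omega\cO_F$. Put $\Omega_\infty=\delta\Omega$. Using $F_\fp=\QQ_p$, define
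\[ h_0=\begin{pmatrix}\bar\tau_0&-\tau_0/\delta\\1&-1/\delta\end{pmatrix}\in\SL_2(\ZZ_p).\]
If $(c_1,d_1)$ is the bottom row of $h_0^{-1}$, then $c_1\tau_0+d_1\in\cO_F\otimes\ZZ_p$ is zero at $\bar\fp$ and a unit at $\fp$. So the rule $e^{2\pi i/p^r}\mapsto\Omega(c_1\tau_0+d_1)/p^r$ identifies $\mu_{p^\infty}$ with the connected group $\mathcal E_0[\fp^\infty]$. Together with the level $N'$ structure given by $\tau_0$, this defines a point $\mathbf x$ of the Igusa tower over $\cO_{\CC_p}$.

We need two results of Katz \cite{Ka76,Ka78}. The first is the $q$-expansion principle. It says that evaluation at $\mathbf x$ extends to uniform limits of sums of modular forms, of varying weights and levels $\Gamma(N')\cap\Gamma_1(p^r)$, and that it has norm at most $1$ for the supremum norm on $q$-expansions.

The second compares $\theta=q\frac{d}{dq}$ with the Maass--Shimura operator $\partial$, which in weight $\kappa$ is $\frac1{2\pi i}\frac{\partial}{\partial\tau}-\frac{\kappa}{4\pi\operatorname{Im}\tau}$. There is a period $\Omega_p\in\cO_{\CC_p}^\times$ such that, for every form $\mathcal E$ of weight $\kappa$ and level $\Gamma(N')\cap\Gamma_1(p^r)$,
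\begin{equation}\label{eq:katz}
(\theta^m\mathcal E)(\mathbf x)=\Big(\frac{2\pi i\,\Omega_p}{\Omega}\Big)^{\kappa+2m}\,\partial^m(\mathcal E|_\kappa h_r)(\tau_0).
\end{equation}
Here $h_r\in\Gamma(N')$ is any element with $h_r^{-1}\equiv h_0\pmod{p^r}$.

By the first result and Proposition \ref{prop:qexp}, the map $\xi\mapsto\mathcal E_\xi(\mathbf x)$ is an $\cO_{\CC_p}$-valued measure $\mu_{g,g'}$ on $K$. Recall that $X=\bigsqcup_jg_jK$. For $g'\in G(\bA_f^p)$, we define a measure $\mu_{\psi,g'}$ on $X$ by
\[ \mu_{\psi,g'}(f)=\sum_j\int_Kf(g_ju)\,d\mu_{g_j,g'}(u).\]
The same two results give, for every finite linear combination of characters of weights $\geq n$,
\begin{equation}\label{eq:kummer}
\Big|\sum_\psi b_\psi\,\mu_{\psi,g'}(f)\Big|_p\leq\sup_\Gamma\Big|\sum_\psi b_\psi\hat\psi\Big|_p\cdot\sup_X|f|_p .
\end{equation}

\subsection{The interpolation formula}

For $x$ classical of weight $\lambda$ and $\psi$ of weight $k\geq n$, put
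\[\mathfrak L(x,\psi)=A(\lambda,k)\,L^S(\rho_x\otimes\psi,0)/\gamma_\fp(\rho_x\otimes\psi,0).\]

\begin{prop}\label{prop:interp}
Let $\phi$ be a form of weight $\lambda$ with eigensystem $x$. Then $\mu_{\psi,g'}(\hat\phi)=\mathfrak L(x,\psi)\,\hat\phi(g')$ for all $g'\in G(\bA^p_f)$.
\end{prop}

We postpone the proof to Section \ref{sec:proof}.

\begin{thm}\label{thm:main}
There is a unique $\cL\in\cZ\hot\cO_{\CC_p}[[\Gamma]]$ such that $\cL(x,\psi)=\mathfrak L(x,\psi)$ for every classical point $x$ and every $\psi$ of weight $k\geq n$. It is already determined by the pairs with $k=n$.
\end{thm}

\begin{proof}
On $\bigcup_{m,U}\cA(m,U)\otimes\CC_p$, let $Z_\psi$ be the operator which acts by $\mathfrak L(x,\psi)$ on the $x$-eigenspace. By Proposition \ref{prop:interp}, we have $(Z_\psi f)(g')=\mu_{\psi,g'}(f)$. The points $g'$ are dense in $X$, so \eqref{eq:kummer} gives
\[ \Big\|\sum b_\psi Z_\psi\Big\|\leq\sup_\Gamma\Big|\sum b_\psi\hat\psi\Big|_p .\]
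The $\hat\psi$ of weight $n$ are the twists of one character by all the characters of $\Gamma$ of finite order, so they span a dense subspace of $C(\Gamma,\CC_p)$. Hence there is a unique measure $Z$ on $\Gamma$, with values in the endomorphisms of $\cC\hot\cO_{\CC_p}$, such that $\int\hat\psi\,dZ=Z_\psi$ for all $\psi$ of weight $\geq n$. Each value of $Z$ acts on $\cA(m,U)\otimes\CC_p$ through $\TT\otimes\CC_p$.

Choose an orthonormal basis $(\epsilon_i)$ of $\cO_{\CC_p}$ over $\cO$, and expand a value of $Z$ as $\sum z_i\epsilon_i$. Then each $z_i$ lies in $\cZ$, and $z_i\to0$ pointwise on $\cC$. Pointwise convergence defines the profinite topology of $\cZ$, which is the $\fm$-adic topology by Theorem \ref{thm:finite}. So $Z$ takes values in $\cZ\hot\cO_{\CC_p}$, and it is the required element $\cL$.

An element of $\cZ\hot\cO_{\CC_p}$ is determined by its action on the dense subspace $\bigcup_U\cA(0,U)\otimes\CC_p$, and hence by its classical values. This gives the uniqueness assertions.
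\end{proof}

\begin{cor}\label{cor:congruences}
There is an integer $r\geq1$ with the following properties.
\begin{enumerate}[(i)]
\item There is a monic polynomial $\mathcal P$ of degree $r$ over $\TT\hot\cO_{\CC_p}[[\Gamma]]$ such that $\mathfrak L(x,\psi)$ is a root of the specialisation $\mathcal P_{x,\psi}$, for all $x$ and $\psi$ as above.
\item Fix $\psi$, a point $x_0:\TT\to\cO_{\CC_p}$ and $m\geq1$. Let $x$ run over the classical points, of all weights and all levels at $p$, with $x\equiv x_0\pmod{p^{rm}}$. Then the values $\mathfrak L(x,\psi)$ lie in at most $r$ classes modulo $p^m$.
\item Outside a nowhere dense closed subset of $\Spec\TT[1/p]$, the map $\Spec\cZ\to\Spec\TT$ is finite \'etale. Near any point of this locus, $\cL$ is given by finitely many analytic functions on the deformation space itself.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) follows from Theorem \ref{thm:finite} and the Cayley--Hamilton theorem. In (ii) we have $\mathcal P_{x_0,\psi}(\mathfrak L(x,\psi))\equiv0\pmod{p^{rm}}$, so $\mathfrak L(x,\psi)$ is congruent modulo $p^m$ to a root of $\mathcal P_{x_0,\psi}$. For (iii), both rings are reduced, and are finite and torsion-free over $\cO[[t_1,\dots,t_D]]$. So both become \'etale over this ring after inverting one non-zero element.
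\end{proof}

\section{The functional equation}

Let $v\nmid p$ be a place of $F$ above $S$. We recall the definition of $\boldsymbol\gamma_v$ from \cite[\S4.3]{HL}. Let $R$ be a complete semilocal Noetherian $W(\overline\FF_p)$-algebra. To a continuous representation of the Weil group of $F_v$ over $R$, \cite[Theorem 1.1]{HM} attaches a quotient $\mathcal N_v(T)/\mathcal D_v(T)$ of Laurent polynomials over $R$. The extreme coefficients of $\mathcal D_v$ are units, and at each point of characteristic zero the quotient is the $\gamma$-factor, with $T=q_v^{-s}$.

Split $\Gamma$ as $\Gamma'\times\Gamma^+$, where $\Gamma^+\cong\ZZ_p$ is the cyclotomic quotient. Apply the theorem over $R=\TT\hot W(\overline\FF_p)[[\Gamma']]$, to the twist of $\rho$ by the universal character of $\Gamma'$. Then substitute for $T$ the class in $\Gamma^+$ of a uniformiser at $v$. This class is non-trivial, so $\mathcal D_v$ becomes an element of $R[[\Gamma^+]]$ which is non-zero modulo every maximal ideal of $R$. By Weierstrass preparation it is not a zero-divisor, here or after extension to $\cZ\hot\cO_{\CC_p}[[\Gamma]]$. We put $\boldsymbol\gamma_v=\mathcal N_v/\mathcal D_v$.

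\begin{thm}\label{thm:FE}
There is a fourth root of unity $w$ such that $\cL=w\,[-1_{\bar\fp}]^n\prod_{v\mid S,\,v\nmid p}\boldsymbol\gamma_v\cdot\cL^\dagger$.
\end{thm}

\begin{proof}
After clearing denominators, it suffices to check the identity at the pairs $(x,\psi)$ with $k=n$. Then $\psi^\dagger$ also has weight $n$. The representation $\Sigma=\Pi\otimes\psi|\cdot|_F^{-n/2}$ is tempered, so all its $\gamma$-factors are finite and non-zero at $\frac12$. Since $\Pi^c\cong\Pi^\vee$, Theorem \ref{thm:main} gives
\[ \cL(x,\psi)=A(\lambda,n)\frac{L^S(\frac12,\Sigma)}{\gamma(\frac12,\Sigma_\fp)},\qquad
\cL^\dagger(x,\psi)=A(\lambda,n)\frac{L^S(\frac12,\Sigma^\vee)}{\gamma(\frac12,\Sigma^\vee_{\bar\fp})}.\]
The complex functional equation says that $L^S(\frac12,\Sigma)=\prod_{v\mid S\infty}\gamma(\frac12,\Sigma_v)\,L^S(\frac12,\Sigma^\vee)$. Moreover, $\gamma(\frac12,\Sigma_{\bar\fp})\gamma(\frac12,\Sigma_{\bar\fp}^\vee)=\omega_\Sigma(-1_{\bar\fp})$, where $\omega_\Sigma$ is the central character. Hence
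\[ \cL(x,\psi)=\gamma(\tfrac12,\Sigma_\infty)\,\omega_\Pi(-1_{\bar\fp})\,\hat\psi(-1_{\bar\fp})^n\prod_{v\mid S,\ v\nmid p}\gamma(\tfrac12,\Sigma_v)\cdot\cL^\dagger(x,\psi).\]

The parameter of $\Sigma_\infty$ is the sum of the characters $(z/|z|)^{2\lambda_j+2(n-j)+1}$. So $\gamma(\frac12,\Sigma_\infty)$ is $(-1)^{|\lambda|}$ times a fixed fourth root of unity. Up to a fixed sign, $(-1)^{|\lambda|}\omega_\Pi(-1_{\bar\fp})$ is the value of $\det\rho_x$ on $-1_{\bar\fp}$. This value is $\pm1$ and $p$ is odd, so it depends only on $\bar\rho$.
\end{proof}

\section{Proof of Proposition \ref{prop:interp}}\label{sec:proof}

We first compute the local integrals. Define a function on $G(\bA_f)$ by
\[ \mathcal F_\xi(g)=f_\xi\big(\iota(g_p,1)h_0\big)\prod_{\ell\neq p}f_\ell\big(\iota(g_\ell,1)\big).\]

\begin{lemma}\label{lem:local}
\leavevmode
\begin{enumerate}[(i)]
\item If $u\in K$ and $\xi'=\xi(u^{-1}\,\cdot\,)$, then $\mathcal F_{\xi'}(g)=\mathcal F_\xi(gu)$.
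\item Let $\phi$ have eigensystem $x$ and be fixed by an open subgroup $U\subseteq K$. Give $K^pU$ volume $1$. Then, for $\operatorname{Re}s$ large,
\[ \Delta(s)\int_{G(\bA_f)}\mathcal F_{1_U}(g)\,\phi(g'g)\,dg=\frac{L^S(\rho_x\otimes\psi,s)}{\gamma_\fp(\rho_x\otimes\psi,s)}\,\phi(g').\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $g\in\GL_n(\QQ_p)$, multiplication of matrices gives
\[ \iota(g,1)h_0=h_0\diag(1,g)=\begin{pmatrix}g&\bar\tau_0\\0&1\end{pmatrix}J\,\mathbf n(-g/\delta).\]
So the factor of $\mathcal F_\xi$ at $p$ is $\psi_\fp(\det g)|\det g|^s\,\Phi_\xi(-g/\delta)$. By \eqref{eq:Phi}, the Fourier transform of $g\mapsto\Phi_\xi(-g/\delta)$ is $u\mapsto\psi_\fp(\det u)\xi(u)$. This implies (i).

For (ii), we may assume that $\phi$ belongs to an irreducible $\sigma$. The integral at $p$ is then the Godement--Jacquet integral of $\sigma_p\otimes\psi_\fp$ at the point $s+\frac{1-n}2$. By the local functional equation \cite[Theorem 3.3]{GJ}, it equals
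\[ \gamma_\fp(\rho_x\otimes\psi,s)^{-1}\int_K\xi(u)\,\sigma_p(u^{-1})\,du .\]
For $\xi=1_U$, the last integral acts as the identity on $\phi$. At $\ell\in S\setminus\{p\}$, the factor of $\mathcal F_\xi$ is the characteristic function of $K_\ell$. At $\ell\notin S$, the unramified calculation of the doubling method gives the Euler factor of $L^S(\rho_x\otimes\psi,s)/\Delta(s)$; see \cite{GPSR} and \cite[\S4.2]{EHLS}.
\end{proof}

Next we compute the moments of the measures $\mu_{g,g'}$. For $\operatorname{Re}s$ large, put
\[ \mathcal K_\lambda(s)=\Delta(s)\sum_{\alpha\in G(\QQ)}\mathcal F_\xi(g'^{-1}\alpha g)\,r_\lambda(\alpha)^{-1}\in\End(W_\lambda).\]

\begin{lemma}\label{lem:moments}
The function $\mathcal K_\lambda(s)$ continues meromorphically and is regular at $s=0$. We have
\[ \int_K\xi(u)\,r_\lambda(u)\,d\mu_{g,g'}(u)=A(\lambda,k)\,\mathcal K_\lambda(0).\]
\end{lemma}

\begin{proof}
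Let $f=f_{\xi,g,g'}$, and let $f'$ be its right translate by $h_0$ at $p$. For large $r$ we have $E(\,\cdot\,,s;f)|_{nk}h_r=E(\,\cdot\,,s;f')$. For $\alpha\in G(\QQ)$ and $h=\iota(\alpha,1)$, we have
\[ f'(h)=\mathcal F_\xi(g'^{-1}\alpha g),\qquad c_h\tau+d_h=\frac{\alpha-z}{1-z},\qquad\text{where } z=\frac{\tau-\tau_0}{\tau-\bar\tau_0}.\]
Therefore, for $\operatorname{Re}s$ large,
\begin{equation}\label{eq:disc}
(1-z)^{-nk}E(\tau,s;f')=\Delta(s)\sum_{\alpha\in G(\QQ)}\frac{\mathcal F_\xi(g'^{-1}\alpha g)}{\det(1-z\alpha^{-1})^{k}}\left(\frac{(1-z\bar z)^n}{|\det(1-z\alpha^{-1})|^2}\right)^s .
\end{equation}
We compare the coefficients of $z^m\bar z^0$ in the Taylor expansions at $z=0$. On the left, this coefficient is $(2\pi i\delta)^m\,\partial^mE(\tau_0,s;f')/m!$; cf.\ \cite[\S5.1]{Za}. For the right side, we use the two Cauchy identities \cite[Chapter I]{Mac}
\[
\det(1-zY)^{-\kappa}=\sum_\lambda z^{|\lambda|}\,\frac{(\kappa)_\lambda}{H_\lambda}\tr r_\lambda(Y),\qquad
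\frac{(\tr Y)^m}{m!}=\sum_{|\lambda|=m}\frac{1}{H_\lambda}\tr r_\lambda(Y).
\]
Here $H_\lambda$ is the product of the hook lengths of $\lambda$, and $(\kappa)_\lambda=\prod_{j=1}^n\prod_{l=1}^{\lambda_j}(\kappa+l-j)$. Setting $\bar z=0$ in \eqref{eq:disc} and applying the first identity with $\kappa=k+s$, we find
\begin{equation}\label{eq:arch}
\frac{(2\pi i\delta)^m}{m!}\,\partial^mE(\tau_0,s;f')=\sum_{|\lambda|=m}\frac{(k+s)_\lambda}{H_\lambda}\tr\mathcal K_\lambda(s).
\end{equation}

To separate the weights $\lambda$, let $\alpha_0\in G(\QQ)\cap K$. Replace $g$ by $\alpha_0^{(p)}g$, where $\alpha_0^{(p)}$ is the image of $\alpha_0$ in $G(\bA_f^p)$, and replace $\xi$ by $\xi(\alpha_0^{-1}\,\cdot\,)$. By Lemma \ref{lem:local}(i), this replaces $\mathcal K_\lambda(s)$ by $r_\lambda(\alpha_0)\mathcal K_\lambda(s)$. The elements $\alpha_0$ are Zariski dense in $\GL_n$, so their images span $\bigoplus_{|\lambda|=m}\End(W_\lambda)$. Also $(k)_\lambda\neq0$, as $k\geq n$. So \eqref{eq:arch} and Proposition \ref{prop:qexp} show that each $\mathcal K_\lambda(s)$ continues meromorphically and is regular at $s=0$. The case $m=0$ shows in addition that $\mu_{\alpha_0^{(p)}g,g'}$ is the image of $\mu_{g,g'}$ under $u\mapsto\alpha_0u$.

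We now turn to the $p$-adic side. Since $\tr\beta=-\delta\tr u_\beta$, the $q$-expansion in Proposition \ref{prop:qexp} gives
\[ \int_K\xi(u)(\tr u)^m\,d\mu_{g,g'}(u)=(-\delta)^{-m}\,(\theta^m\mathcal E_\xi)(\mathbf x).\]
For $|\lambda|=m$, the definitions of $B_k$ and $\Omega_\infty$ give
\[ (-\delta)^{-m}\Big(\frac{2\pi i\,\Omega_p}{\Omega}\Big)^{nk+2m}\,\frac{(k)_\lambda}{(2\pi i\delta)^{m}B_k}=A(\lambda,k).\]
Combine these two formulae with \eqref{eq:katz}, \eqref{eq:arch} and the second Cauchy identity, and make the substitution above. We obtain, for every $\alpha_0\in G(\QQ)\cap K$,
\[ \sum_{|\lambda|=m}\frac1{H_\lambda}\tr\left(r_\lambda(\alpha_0)\Big[\int_K\xi(u)r_\lambda(u)\,d\mu_{g,g'}(u)-A(\lambda,k)\,\mathcal K_\lambda(0)\Big]\right)=0 .\]
By Zariski density again, each bracket vanishes.
\end{proof}

We can now finish the proof. Choose an open normal subgroup $U\subseteq K$ which fixes $\phi$. On the coset $g_juU$, the function $\hat\phi$ is $g\mapsto\phi(g_ju)r_\lambda(g_p)$. Apply Lemma \ref{lem:moments} to each $\xi=1_{uU}$, and use Lemma \ref{lem:local}(i) and the transformation law of $\phi$. We find that $\mu_{\psi,g'}(\hat\phi)/A(\lambda,k)$ is the value at $s=0$ of
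\[ \Delta(s)\sum_j\sum_{u\in K/U}\sum_{\alpha\in G(\QQ)}\mathcal F_{1_U}(g'^{-1}\alpha g_ju)\,\phi(\alpha g_ju)
=\Delta(s)\int_{G(\bA_f)}\mathcal F_{1_U}(g)\,\phi(g'g)\,dg .\]
The equality holds because the elements $\alpha g_ju$ form a set of representatives for $G(\bA_f)/K^pU$. Since $\phi(g')=\hat\phi(g')$, Lemma \ref{lem:local}(ii) gives the Proposition. \qed

\begin{thebibliography}{BHHMS}

\bibitem[Bj]{Bj} J.-E. Bj\"ork, \emph{The Auslander condition on Noetherian rings}, Lecture Notes in Math. 1404, Springer, 1989.

\bibitem[BHHMS]{BHHMS} C. Breuil, F. Herzig, Y. Hu, S. Morra and B. Schraen, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for $\GL_2$}, Invent. Math. 234 (2023).

\bibitem[Car]{Car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).

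\bibitem[CH]{CH} G. Chenevier and M. Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. 1 (2013).

\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. 37 (2024).

\bibitem[DPS]{DPS} G. Dospinescu, V. Pa\v{s}k\=unas and B. Schraen, \emph{Infinitesimal characters in arithmetic families}, arXiv:2012.01041.

\bibitem[Eis]{Eis} E. Eischen, \emph{A $p$-adic Eisenstein measure for unitary groups}, J. Reine Angew. Math. 699 (2015).

\bibitem[EHLS]{EHLS} E. Eischen, M. Harris, J. Li and C. Skinner, \emph{$p$-adic $L$-functions for unitary groups}, Forum Math. Pi 8 (2020).

\bibitem[Em]{Em} M. Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).

\bibitem[GN]{GN} T. Gee and J. Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).

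\bibitem[GPSR]{GPSR} S. Gelbart, I. Piatetski-Shapiro and S. Rallis, \emph{Explicit constructions of automorphic $L$-functions}, Lecture Notes in Math. 1254, Springer, 1987.

\bibitem[GJ]{GJ} R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, Springer, 1972.

\bibitem[HL]{HL} Z. Hao and D. Loeffler, \emph{$p$-adic Rankin--Selberg $L$-functions in universal deformation families and functional equations}, arXiv preprint, 2024.

\bibitem[HM]{HM} D. Helm and G. Moss, \emph{Deligne--Langlands gamma factors in families}, arXiv:1510.08743.

\bibitem[Kar]{Kar} M. Karel, \emph{Functional equations of Whittaker functions on $p$-adic groups}, Amer. J. Math. 101 (1979).

\bibitem[Ka76]{Ka76} N. Katz, \emph{$p$-adic interpolation of real analytic Eisenstein series}, Ann. of Math. 104 (1976).

\bibitem[Ka78]{Ka78} N. Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent. Math. 49 (1978).

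\bibitem[Lab]{Lab} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in: On the stabilization of the trace formula, International Press, 2011.

\bibitem[Lau]{Lau} G. Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. 57 (1988).

\bibitem[Loe]{Loe} D. Loeffler, \emph{$p$-adic $L$-functions in universal deformation families}, Ann. Math. Qu\'e. 47 (2023).

\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem[Mar]{Mar} D. Marcil, \emph{$p$-adic $L$-functions for $P$-ordinary Hida families on unitary groups}, arXiv:2409.03783.

\bibitem[ST]{ST} P. Schneider and J. Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).

\bibitem[Sen]{Sen} S. Sen, \emph{The analytic variation of $p$-adic Hodge structure}, Ann. of Math. 127 (1988).

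\bibitem[Shi]{Shi} G. Shimura, \emph{Euler products and Eisenstein series}, CBMS Regional Conference Series in Mathematics 93, Amer. Math. Soc., 1997.

\bibitem[Shin]{Shin} S. W. Shin, \emph{On the cohomological base change for unitary similitude groups}, appendix to a paper of W. Goldring, Compos. Math. 150 (2014).

\bibitem[Sor]{Sor} R. Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.

\bibitem[Za]{Za} D. Zagier, \emph{Elliptic modular forms and their applications}, in: The 1-2-3 of modular forms, Springer, 2008.

\end{thebibliography}

\end{document}
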